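\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\newtheorem{assumptionH}{\textbf{H}\hspace{-3pt}}

\def\PP{\mathbb{P}}
\def\PE{\mathbb{E}}
\def\rme{\mathrm{e}}
\def\eps{\varepsilon}
\def\Var{\operatorname{Var}}
\def\Poor{\mathcal{P}}
\def\Near{\mathcal{N}}
\def\Good{\mathcal{G}}
\def\Hone{\textbf{H}\ref{H1}}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}

\begin{document}

\title{Fluctuations of the longest common subsequence of uniform random words over a large alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L_n$ be the length of a longest common subsequence of two independent uniform words of length $n$ over $q$ letters. Chv\'atal and Sankoff conjectured that its variance is $o(n^{2/3})$, and Waterman that it is linear. We determine the fluctuation exponent for every fixed $q$ above an absolute constant. The probability that $L_n$ falls in any given interval of length $\sqrt{n}/(\log n)^{3/2}$ tends to zero, so that $n/(\log n)^3\le \Var L_n\le n$ for large $n$. The main step is a bound on the number of nearly optimal alignments. One lemma in its proof uses Le Cam's square root identity, applied to a likelihood ratio which is far from one pointwise. The logarithmic factor is not removed, and small alphabets are not covered.
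\end{abstract}

\section{Introduction}
\label{sec:intro}
Common subsequences are a standard means of comparing long strings in biology and computer science. Their behaviour on random input has been studied since \cite{CS75}. Consider words over the alphabet $\{0,\dots,q-1\}$. An \emph{alignment} of two words $x$ and $y$ is a sequence of pairs $(r_1,c_1),\dots,(r_m,c_m)$, strictly increasing in both coordinates, with $x_{r_s}=y_{c_s}$ for all $s$. The pairs are called \emph{matches}, the $r_s$ \emph{rows} and the $c_s$ \emph{columns}. Let $L(x,y)$ be the largest number of matches in an alignment. For independent uniform words $X$ and $Y$ of lengths $a$ and $b$, set
\begin{equation}
\label{eq:defL}
L_{a,b}=L(X,Y)\,,\qquad L_n=L_{n,n}\,.
\end{equation}
By superadditivity, $\PE L_n/n$ converges to its supremum $\gamma=\gamma_q$. It is shown in \cite{KLM05} that $\gamma_q\sqrt q\to2$ as $q\to\infty$.

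Much less is known about the fluctuations. Steele \cite{Ste86} proved that $\Var L_n\le n$. Chv\'atal and Sankoff \cite{CS75} conjectured that $\Var L_n=o(n^{2/3})$, whereas Waterman \cite{Wat94} conjectured that the variance is of order $n$. The question also bears on the limit law, since the central limit theorem of \cite{HI23} is conditional on a lower bound for the variance.

Linear lower bounds have been obtained for models with a built-in asymmetry. Examples are strongly biased binary letters \cite{LM09}, one dominant letter \cite{HM16}, and a periodic word compared with a random one \cite{BC22}. The method of \cite{LM09} is to find a local change of one word which moves the score in a definite direction. For uniform letters, a natural change is to break up a run of equal letters. The effect of an artificially inserted run of length larger than $\sqrt n$ was analysed in \cite{AHM14}, where the short runs that occur naturally were studied by simulation. The difficulty with a short run is that it could attract the optimal alignment to a distant part of the other word in which its letter is abundant. To our knowledge, no lower bound of polynomial order on $\Var L_n$ was known for uniform letters, for any $q$.

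We prove that, for every fixed $q$ larger than an absolute constant and all large $n$,
\begin{equation}
\label{eq:intro}
\frac{n}{(\log n)^3}\le\Var L_n\le n\,,
\end{equation}
and that the fluctuations are of order $n^{1/2+o(1)}$ in probability. For these alphabets the conjecture of Chv\'atal and Sankoff is therefore false, and the exponent predicted by Waterman is correct. This falls short of Waterman's conjecture in two respects: a logarithmic factor remains, and the threshold on $q$, although effective, is very large.

An elementary identity used in Lemma~\ref{lem:lecam} appears in the work of Durmus, Le Corff, Moulines and Roberts \cite{DLMR17} on the Random Walk Metropolis algorithm. Following Le Cam \cite{LeC86}, they write a likelihood ratio that has no pointwise expansion as $(1+\zeta)^2$. As it has mean one,
\begin{equation}
\label{eq:lecam}
2\,\PE[\zeta]=-\PE[\zeta^2]\,,
\end{equation}
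and the second order term of the log-likelihood is obtained from first order information alone. We apply this to a Gibbs measure on the positions at which an alignment may cross a given row, before and after one letter is resampled. The first order term is the density of matches, which is small for large $q$. By \eqref{eq:lecam} the Hellinger distance between the two measures is then small, and this forces them to be localized. A run therefore has too few positions to choose from. A second Hellinger estimate converts this fact into fluctuations. Hellinger distances were used for lower bounds on fluctuations in \cite{Cha19}, and our localization argument is close in spirit to the overlap estimates for directed polymers in \cite{CH02,CSY03}.

Section~\ref{sec:loc} deals with nearly optimal alignments. Proposition~\ref{prop:holes} shows that skipping rows or columns is costly, and Theorem~\ref{thm:loc} is the localization result. In Section~\ref{sec:fluct} we compare the effect of a repeated letter with that of a fresh one. This leads to our main result, Theorem~\ref{thm:main}, which contains \eqref{eq:intro}. Sections~\ref{sec:proofs:loc} and~\ref{sec:proofs:fluct} contain the proofs.

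\section{Nearly optimal alignments at a typical cut}
\label{sec:loc}
We write $x(a,b]$ for the segment $x_{a+1}\cdots x_b$ of a word $x$. The phrase ``$q$ is large'' means that $q$ exceeds an absolute constant. All limits are taken as $n\to\infty$ with $q$ fixed, and ``with high probability'' means with probability tending to one. The two words are allowed to have slightly different lengths.

\begin{assumptionH}
\label{H1}
The words $X$ and $Y$ are uniform, of lengths $N=N_n$ and $n$, with $N/n\to1$. The cut $I$ is uniform on $\{0,\dots,N\}$, and $X$, $Y$, $I$ are independent.
\end{assumptionH}

For $0\le j\le j'\le n$, define
\begin{equation}
\label{eq:defD}
\begin{gathered}
F(j)=L\bigl(X(0,I],Y(0,j]\bigr)\,,\qquad B(j)=L\bigl(X(I,N],Y(j,n]\bigr)\,,\\
D(j,j')=L(X,Y)-F(j)-B(j')\,.
\end{gathered}
\end{equation}
Thus $D(j,j')\ge0$ is the cost of skipping the columns $(j,j']$ at the cut. It is nondecreasing in $j'$, and $\min_jD(j,j)=0$. Let $X^v$ be the word obtained by inserting a word $v$ after the first $I$ letters of $X$. Splitting an alignment at both ends of $v$ gives
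\begin{equation}
\label{eq:insert}
L(X^v,Y)-L(X,Y)=\max_{j\le j'}\bigl\{L\bigl(v,Y(j,j']\bigr)-D(j,j')\bigr\}\,.
\end{equation}
For an inserted run to be useful, $Y$ must therefore have a cheap segment in which the letter of the run occurs often. Such a segment is either long, or short and of rare content. Our first result excludes long cheap segments.

\begin{proposition}
\label{prop:holes}
Assume \Hone\ and that $q$ is large. The following hold with an absolute constant $\eps>0$.
\begin{enumerate}[label=(\roman*)]
\item Let $\ell=\ell_n\to\infty$ with $\ell=o(n)$. There are sets $\Poor_\ell$ of words of length $\ell$, with $|\Poor_\ell|\le2q^\ell\exp(-\eps\ell/\sqrt q)$ for large $n$, such that
\[
\PP\bigl[\exists j:\ Y(j,j+\ell]\notin\Poor_\ell\,,\ D(j,j+\ell)\le\eps\ell/\sqrt q\,\bigr]\to0\,.
\]
\item Let $R=R_n=o(n)$ with $R/\log n\to\infty$. With high probability, $I+R\le N$ and erasing $X(I,I+R]$ lowers $L(X,Y)$ by at least $\eps R/\sqrt q$.
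\end{enumerate}
\end{proposition}
\begin{proof}
See Section~\ref{sec:proof:holes}.
\end{proof}

A segment of rare content can be expected among the cheap ones only if cheap positions are numerous. To count them, set $\lambda=(\log q)/100$ and
\begin{equation}
\label{eq:defZ}
Z=\sum_{j=0}^n\rme^{\lambda\{F(j)+B(j)\}}\,,\qquad p_j=\frac{\rme^{\lambda\{F(j)+B(j)\}}}{Z}\,,\qquad \Phi=\log Z-\lambda L(X,Y)\,.
\end{equation}
Then $0\le\Phi\le\log(n+1)$ and $p_j=\rme^{-\Phi-\lambda D(j,j)}$.

Resampling one letter of $X$ multiplies each term of $Z$ by $\rme^{-\lambda}$, $1$ or $\rme^{\lambda}$. The likelihood ratio between the new Gibbs measure and the old one thus has jumps of size $q^{1/100}$. The next lemma, a consequence of \eqref{eq:lecam}, takes the place of a Taylor expansion.

\begin{lemma}
\label{lem:lecam}
Let $p$ be a probability vector, let $\Delta_j\in\{-1,0,1\}$, and suppose that $\rme^\lambda\ge24$. Then
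\[
\log\sum_jp_j\rme^{\lambda\Delta_j}\ge-\lambda\,p(\Delta=-1)+\min\Bigl\{\frac{\rme^\lambda}{4}\,p(\Delta=1),\ \log2\Bigr\}\,.
\]
\end{lemma}
\begin{proof}
See Section~\ref{sec:proof:lecam}.
\end{proof}

Heuristically, an alignment loses a match with probability of order $q^{-1/2}$ when a row is resampled, and gains one with a probability of the same order. If $\Phi$ is large, then $p$ is spread over many alignments, which gain from different letters. Both $p(\Delta=-1)$ and $p(\Delta=1)$ are then of order $q^{-1/2}$, and Lemma~\ref{lem:lecam} shows that $\log Z$ increases on average. But resampling preserves the law of $X$, so this can happen only rarely.

\begin{theorem}
\label{thm:loc}
Assume \Hone\ and that $q$ is large. Then $\PP[\Phi\ge1.2\log\log n]\to0$.
\end{theorem}
\begin{proof}
See Section~\ref{sec:proof:loc}.
\end{proof}

The content of a segment affects the cost of all the other segments, so a union bound over cheap positions is not immediate. The normalization of $p$ provides a substitute.

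\begin{proposition}
\label{prop:content}
Assume \Hone. For $1\le\ell\le n$, any set $\mathcal Y$ of words of length $\ell$, and all $s,d\ge0$,
\[
\PP\bigl[\Phi\le s\,,\ \exists j:\ Y(j,j+\ell]\in\mathcal Y\,,\ D(j,j+\ell)\le d\bigr]\le\rme^{s+\lambda d}\,|\mathcal Y|\,q^{-\ell}\,.
\]
\end{proposition}
\begin{proof}
See Section~\ref{sec:proof:content}.
\end{proof}

\section{Fluctuations of the optimal score}
\label{sec:fluct}
Let $0^k$ be the word made of $k$ zeros. Inserting a short run at a uniform position hardly changes the law of a uniform word.

\begin{lemma}
\label{lem:plant}
Assume \Hone\ and let $k\ge1$. The law of $X^{0^k}$ has a density $f$ with respect to the uniform law on words of length $N+k$, and
\[
\tfrac12\|f-1\|_1\le\|\sqrt f-1\|_2\le\bigl\{3q^k/(N+1)\bigr\}^{1/2}\,.
\]
\end{lemma}
\begin{proof}
See Section~\ref{sec:proof:plant}.
\end{proof}

The next two propositions show that a word can be lengthened by one letter in two ways with different effects. Extending a run almost never raises the score, while a fresh letter does so with probability bounded away from zero.

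\begin{proposition}
\label{prop:run}
Assume \Hone\ and that $q$ is large. Let $t=\ceil{2.8\log\log n/\log q}$. Then
\[
\PP\bigl[L(X^{0^t},Y)>L(X^{0^{t-1}},Y)\bigr]\to0\,.
\]
\end{proposition}
\begin{proof}
See Section~\ref{sec:proof:run}.
\end{proof}

\begin{proposition}
\label{prop:fresh}
Assume \Hone\ and that $q$ is large. Let $\xi$ be a uniform letter independent of $(X,Y,I)$. There is an absolute constant $c_1>0$ such that, with high probability,
\[
\PP\bigl[L(X^\xi,Y)=L(X,Y)+1\,\big|\,X,Y\bigr]\ge c_1/(2\sqrt q)\,.
\]
\end{proposition}
\begin{proof}
See Section~\ref{sec:proof:fresh}.
\end{proof}

By Lemma~\ref{lem:plant}, the two operations start from nearly the same law and end in nearly the same law. This is possible only if the law of the score is almost invariant under a unit shift, and hence widely spread.

\begin{theorem}
\label{thm:main}
There is an absolute constant $q_0$ such that, for every fixed $q\ge q_0$ and every $M>0$,
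\[
\lim_{n\to\infty}\ \sup_{x\in\mathbb R}\ \PP\Bigl[\,|L_n-x|\le\frac{M\sqrt n}{(\log n)^{3/2}}\Bigr]=0\,.
\]
In particular, \eqref{eq:intro} holds for all large $n$, and $\log|L_n-\PE L_n|/\log n\to1/2$ in probability.
\end{theorem}
\begin{proof}
See Section~\ref{sec:proof:main}.
\end{proof}

\begin{example}[Insertion and deletion distance]
The least number of insertions and deletions that transform one word of length $n$ into another is $2(n-L_n)$. A shortest common supersequence has length $2n-L_n$. For uniform words with $q\ge q_0$, both quantities therefore have variance $n^{1-o(1)}$.
\end{example}

\section{Proofs of Section~\ref{sec:loc}}
\label{sec:proofs:loc}
We fix the absolute constants
\[
A=160^2\,,\qquad\eps=\frac1{800A^2}\,,\qquad A_1=\frac{100}{\eps^2}\,,
\]
and we fix $\eta>0$ such that
\begin{equation}
\label{eq:eta}
2\sqrt{10\eta}\le\exp\{-4(2+A_1)/\eps\}\,.
\end{equation}
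Set $c_1=\eps\eta^2/8$. Whenever an optimal alignment is needed, we take the first one in lexicographic order.

We use McDiarmid's inequality \cite{McD89}. If a function of $m$ independent variables changes by at most $1$ when one variable is changed, then it exceeds its mean by $z>0$ with probability at most $\exp(-2z^2/m)$. The same bound holds for the lower tail.

\subsection{Proof of Lemma~\ref{lem:lecam}}
\label{sec:proof:lecam}
Let $S=\sum_jp_j\rme^{\lambda\Delta_j}$. The claim is clear if $S\ge2$, so suppose that $S<2$. Define
\[
\zeta_j=(\rme^{\lambda\Delta_j}/S)^{1/2}-1\,.
\]
Since $\sum_jp_j(1+\zeta_j)^2=1$, we have $2\sum_jp_j\zeta_j=-\sum_jp_j\zeta_j^2$, which is \eqref{eq:lecam}. Using $\log(1+\zeta)\le\zeta$,
\[
\lambda\sum_jp_j\Delta_j-\log S=2\sum_jp_j\log(1+\zeta_j)\le-\sum_jp_j\zeta_j^2\,.
\]
If $\Delta_j=1$, then $\zeta_j\ge(\rme^\lambda/2)^{1/2}-1\ge\rme^{\lambda/2}/2$, because $\rme^\lambda\ge24$. Hence $\log S\ge-\lambda p(\Delta=-1)+\rme^\lambda p(\Delta=1)/4$.

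\subsection{Proof of Proposition~\ref{prop:holes}}
\label{sec:proof:holes}
Two lemmas are needed. The first collects standard estimates.

\begin{lemma}
\label{lem:basic}
Let $a,b\ge0$ be integers and $u=\sqrt{ab/q}$.
\begin{enumerate}[label=(\roman*)]
\item For every integer $m\ge4u$, $\PP[L_{a,b}\ge m]\le2^{-m}$. Moreover $\PE L_{a,b}\le4u+1$.
\item If $10\le u\le\min(a,b)$, then $\PP[L_{a,b}\le u/10]\le\rme^{-u/20}$.
\item We have $\gamma\ge1/(10\sqrt q)$ and $\PE L_{a,b}\le\gamma(a+b)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $m\ge1$ the probability is at most $\binom am\binom bmq^{-m}\le(\rme^2u^2/m^2)^m$, and $\rme^2/16<1/2$. Summing over $m$ gives the bound on the mean.

(ii) Let $k=\floor{u/2}\ge0.4u$. Take $k$ disjoint segments of length $a'=\floor{a/k}$ in the first word, and $k$ of length $b'=\floor{b/k}$ in the second. Then $a'b'\ge ab/(4k^2)\ge q$. The number of pairs of equal letters between two such segments is a sum of pairwise independent indicators with mean $a'b'/q\ge1$. By the second moment inequality it is positive with probability at least $1/2$. So $L_{a,b}$ dominates a binomial variable with parameters $k$ and $1/2$, which is at most $k/4$ with probability at most $\rme^{-k/8}$.

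(iii) The first bound follows from (ii). For the second, concatenation gives $\PE L_{a,b}+\PE L_{b,a}\le\PE L_{a+b}\le\gamma(a+b)$.
\end{proof}

The second lemma says that an optimal alignment has moderate slope and density in most windows. Related results on its shape are in \cite{HMa16}. Let $c(i)$ be the last column that the optimal alignment of $X$ and $Y$ matches with a row in $(0,i]$, with $c(i)=0$ if there is none.

\begin{lemma}
\label{lem:shape}
Assume \Hone, and let $r=r_n\to\infty$ with $r=o(n)$. With high probability, $I+r\le N$,
\[
r/A\le c(I+r)-c(I)\le Ar\,,
\]
and the optimal alignment has at most $Ar/\sqrt q$ matches in the rows $(I,I+r]$.
\end{lemma}
\begin{proof}
Fix $\delta>0$ and $\sigma\in\{0,\dots,r-1\}$. Cut $X$ after the positions $\sigma,\sigma+r,\sigma+2r,\dots$ into pieces $x^1,\dots,x^m$ of lengths $a_k$. Here $m\le N/r+2=o(n)$. The inner pieces, those with $1<k<m$, have length $r$.

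Consider a cutting of $Y$ into $m$ possibly empty pieces $y^k$ of lengths $b_k$, together with a set $S\subset\{1,\dots,m\}$. There are at most $2^m\binom{n+m}{m}=\rme^{o(n)}$ such choices. We also have $\PE L_{N,n}=\gamma n+o(n)$. By McDiarmid's inequality, outside an event whose probability tends to zero uniformly in $\sigma$,
\begin{equation}
\label{eq:allcuts}
L(X,Y)\ge\gamma n-\delta n\qquad\text{and}\qquad\sum_{k\in S}L(x^k,y^k)\le\sum_{k\in S}\PE L_{a_k,b_k}+\delta n
\end{equation}
for all these choices simultaneously.

Now cut $Y$ after the positions $c(\sigma),c(\sigma+r),\dots$, so that $L(X,Y)\le\sum_kL(x^k,y^k)$. Taking all the indices in \eqref{eq:allcuts} gives, for large $n$,
\[
\sum_{k=1}^m\bigl\{\gamma(a_k+b_k)/2-\PE L_{a_k,b_k}\bigr\}\le3\delta n\,.
\]
Every term is nonnegative by Lemma~\ref{lem:basic}(iii). For an inner piece with $b_k\notin[r/A,Ar]$ we have $\sqrt{rb_k}\le(r+b_k)/160$. By Lemma~\ref{lem:basic}(i) and (iii), its term is then at least
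\[
\frac{r+b_k}{\sqrt q}\Bigl(\frac1{20}-\frac4{160}\Bigr)-1\ge\frac r{50\sqrt q}\,.
\]
So there are at most $150\,\delta\sqrt q\,n/r$ such pieces.

Next let $S$ be the set of inner pieces with $b_k\le Ar$ and $L(x^k,y^k)>Ar/\sqrt q$. For these pieces, $\PE L_{r,b_k}\le4r\sqrt{A/q}+1\le Ar/(2\sqrt q)$. Hence \eqref{eq:allcuts} gives $|S|\le2\delta\sqrt q\,n/(Ar)$.

As $\sigma$ varies, the inner pieces run through the windows $(i,i+r]$ with $0\le i\le N-r$. The probability that the conclusion fails is therefore at most $151\,\delta\sqrt q+o(1)$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holes}]
(i) Let $K=\ceil{\ell/(40A)^2}$, and let $W$ be a uniform word of length $K$ independent of $(X,Y,I)$. Set $u=\sqrt{K\ell/q}\ge\ell/(40A\sqrt q)$. Let $\Poor_\ell$ be the set of words $y$ of length $\ell$ with $\PP[L(W,y)\le u/10]>1/2$. For $q\ge(40A)^2$ and large $n$, Lemma~\ref{lem:basic}(ii) applies. Markov's inequality then gives
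\[
|\Poor_\ell|\,q^{-\ell}\le2\rme^{-u/20}\le2\rme^{-\eps\ell/\sqrt q}\,.
\]
Suppose that the event in the statement occurs. By \eqref{eq:insert}, with conditional probability at least $1/2$ given $(X,Y,I)$,
\begin{equation}
\label{eq:biggain}
L(X^W,Y)-L(X,Y)>\frac u{10}-\frac{\eps\ell}{\sqrt q}\ge\frac\ell{800A\sqrt q}\ge\frac{AK}{\sqrt q}\,,
\end{equation}
for large $n$. The left side is at most the number of matches that the optimal alignment of $X^W$ and $Y$ has in the rows $(I,I+K]$. The word $X^W$ is uniform and independent of $(Y,I)$. The law of $I$ is within $o(1)$, in total variation, of the uniform law on $\{0,\dots,N+K\}$. By Lemma~\ref{lem:shape} with $r=K$, the probability of \eqref{eq:biggain} tends to zero.

(ii) Condition on $I+R\le N$. Let $W=X(I,I+R]$, and let $X^\circ$ be $X$ with this segment erased. Then $(X^\circ,Y,I)$ satisfies \Hone\ with length $N-R$, and $W$ is uniform and independent of it.

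Apply Lemma~\ref{lem:shape} to $(X^\circ,Y,I)$ with $r=\ceil{R/(1600A^3)}$, and remove the matches in the rows $(I,I+r]$ from the optimal alignment. With high probability this leaves a segment of $Y$ of length $b=\ceil{r/A}$ which can be skipped at the cut, at a cost of at most $Ar/\sqrt q$. Let $q\ge1600A^4$. By Lemma~\ref{lem:basic}(ii) and a union bound, with high probability every segment $y$ of $Y$ of length $b$ satisfies
\[
L(W,y)\ge\frac1{10}\sqrt{\frac{Rb}q}\ge\frac R{400A^2\sqrt q}\,.
\]
The union bound is valid because $R/\log n\to\infty$. By \eqref{eq:insert}, for large $n$,
\[
L(X,Y)-L(X^\circ,Y)\ge\frac R{400A^2\sqrt q}-\frac{Ar}{\sqrt q}\ge\frac{\eps R}{\sqrt q}\,.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}
\label{sec:proof:loc}
Let $w=\ceil{\eta\sqrt q}$. As $q$ is large, $w\le2\eta\sqrt q$. A \emph{block} is an integer interval $((k-1)w,kw]$. For a block $\beta$ of columns, let $Y[\beta]$ be the set of letters of $Y$ in these columns.

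Two consecutive matches $(r,c)$ and $(r',c')$ of an alignment form a \emph{gap}. If $r'-r>2w$ and $c'-c>2w$, the open intervals $(r,r')$ and $(c,c')$ both contain a block. The first such blocks are called the \emph{row block} and the \emph{column block} $\beta$ of the gap. The gap is \emph{open} if in addition $|Y[\beta]|=w$. Writing a letter of $Y[\beta]$ in a row of the row block allows one more match to be added to the alignment.

\begin{lemma}
\label{lem:gaps}
Assume \Hone\ and that $q$ is large. Let $R=R_n$ be integers with $R/\log n\to\infty$. With high probability, the following hold.
\begin{enumerate}[label=(\roman*)]
\item Consider any alignment of a segment of $X$ of length at most $R$ with a segment of $Y$ of length at most $A_1R$. If it has at least $\eps R/(2\sqrt q)$ matches, then it has at least $\eps R/(8\sqrt q)$ open gaps.
\item Consider any two disjoint intervals of at most $A_1R$ columns. Let $\beta_1<\dots<\beta_k$ be blocks in the first and $\beta'_1<\dots<\beta'_k$ blocks in the second, each carrying $w$ distinct letters. Then $\sum_{s=1}^k|Y[\beta_s]\cap Y[\beta'_s]|\le2A_1R/w$.
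\end{enumerate}
\end{lemma}
\begin{proof}
(i) For large $n$, a counterexample has $k\ge\eps R/(4\sqrt q)$ gaps, of which at least $k/2$ are not open. Fix its first match, the row and column increments $(h_s,h'_s)_{s\le k}$, and the set $T$ of gaps that are not open. Let $\kappa(h,h')=1$ if $\min(h,h')\le2w$, and $\kappa(h,h')=w^2/(2q)$ otherwise.

Given $Y$, the prescribed matches all occur with probability $q^{-k-1}$, since they involve distinct letters of $X$. A block has a repeated letter with probability at most $w^2/(2q)$, and different gaps have disjoint column blocks. Also $\sum_s(h_s+h'_s)\le(1+A_1)R$. The probability of this configuration is therefore at most
\[
\rme^{(1+A_1)R/\sqrt q}\ \prod_{s=1}^k\frac{\rme^{-(h_s+h'_s)/\sqrt q}}{q}\ \prod_{s\in T}\kappa(h_s,h'_s)\,.
\]
Since $\sum_{h\ge1}\rme^{-h/\sqrt q}\le\sqrt q$, we have
\[
\sum_{h,h'\ge1}\frac{\rme^{-(h+h')/\sqrt q}}q\le1\,,\qquad\sum_{h,h'\ge1}\frac{\rme^{-(h+h')/\sqrt q}}q\,\kappa(h,h')\le\frac{4w}{\sqrt q}+\frac{w^2}{2q}\le10\eta\,.
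\]
Sum over the increments, over $T$, over $k$ and over the first match. By \eqref{eq:eta}, the total is at most
\[
Nn\,\rme^{(1+A_1)R/\sqrt q}\sum_{k\ge\eps R/(4\sqrt q)}\bigl(2\sqrt{10\eta}\bigr)^k\le2Nn\,\rme^{-R/\sqrt q}\to0\,.
\]

(ii) Let $m=\ceil{A_1R/w}$, so that $m\le2A_1R/w$ for large $n$. Each interval contains at most $m$ blocks, and there are at most $n^24^m$ choices of the two sequences of blocks. Suppose that the sum is at least $m$. Then $m$ pairs $(c,c')\in\bigcup_s\beta_s\times\beta'_s$ satisfy $Y_c=Y_{c'}$. The letters within each block are distinct, so these pairs involve $2m$ distinct columns. For a given choice of blocks, this has probability at most $\binom{mw^2}mq^{-m}\le(4\rme\eta^2)^m$. Finally $n^2(16\rme\eta^2)^m\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let $R=\ceil{(\log n)^{1.1}}$ and $\ell=A_1R$. Let $\Good$ be the event, depending on $(X,Y,I)$, that all of the following hold.
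\begin{enumerate}[label=(\alph*)]
\item $D(j,j+\ell)>\eps\ell/\sqrt q$ for all $0\le j\le n-\ell$.
\item $I+R\le N$, and erasing $X(I,I+R]$ lowers $L(X,Y)$ by at least $\eps R/\sqrt q$.
\item $L(x,y)\le\eps\ell/(2\sqrt q)=50R/(\eps\sqrt q)$ for all segments $x$ of $X$ and $y$ of $Y$ of lengths at most $R$ and $\ell$ respectively.
\item Both conclusions of Lemma~\ref{lem:gaps} hold.
\end{enumerate}
By a union bound, with high probability no segment of $Y$ belongs to $\Poor_\ell$. Hence (a) and (b) hold with high probability by Proposition~\ref{prop:holes}. So does (c), by Lemma~\ref{lem:basic}(i) and a union bound, since $50R/(\eps\sqrt q)=5\sqrt{R\ell/q}$. Thus $\PP[\Good]\to1$.

\medskip
\emph{Step 1: the nearly optimal alignments.} Work on $\Good$, with $n$ large. Let
\[
\Near=\{j:D(j,j)\le2\log n\}\,.
\]
As $\lambda\ge1$ and $\Phi\ge0$, we have $p(\Near^c)\le(n+1)/n^2$. For $j\in\Near$, let $\pi_j$ be the optimal alignment of $X(I,N]$ with $Y(j,n]$. Let $\pi_j^R$ be its part in the rows $(I,I+R]$.

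We claim that $\pi_j^R$ lies in the columns $(j,j+\ell]$. If not, then $j+\ell\le n$, and every match of $\pi_j$ in these columns belongs to $\pi_j^R$. By (c) there are at most $\eps\ell/(2\sqrt q)$ such matches. Removing them gives
\[
D(j,j+\ell)\le2\log n+\frac{\eps\ell}{2\sqrt q}\le\frac{\eps\ell}{\sqrt q}\,,
\]
which contradicts (a).

Next, join $\pi_j\setminus\pi_j^R$ to an alignment attaining $F(j)$. The result avoids the rows $(I,I+R]$, so (b) gives $D(j,j)+|\pi_j^R|\ge\eps R/\sqrt q$. Together with (c), this yields
\begin{equation}
\label{eq:size}
\frac{\eps R}{2\sqrt q}\le|\pi_j^R|\le\frac{50R}{\eps\sqrt q}\,.
\end{equation}
By (d), $\pi_j^R$ has at least $\eps R/(8\sqrt q)$ open gaps.

\medskip
\emph{Step 2: resampling one letter.} Let $J$ be uniform on $(I,I+R]$ and let $\xi$ be a uniform letter, chosen independently given $(X,Y,I)$. Let $X'$ be $X$ with $X_J$ replaced by $\xi$. If $I+R>N$, set $X'=X$. Primes denote quantities computed from $(X',Y,I)$, and $\bar\PE$ denotes expectation given $(X,Y,I)$. Put $\Delta_j=B'(j)-B(j)\in\{-1,0,1\}$. Then
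\[
Z'/Z=\sum_jp_j\rme^{\lambda\Delta_j}\,.
\]

Work on $\Good$. If $j\in\Near$ and $\Delta_j=-1$, then row $J$ is matched in $\pi_j^R$. By \eqref{eq:size},
\begin{equation}
\label{eq:loss}
\bar\PE\bigl[p(\Delta=-1)\bigr]\le\frac{50}{\eps\sqrt q}+p(\Near^c)\,.
\end{equation}
For $j\in\Near$, let $G_j$ be the indicator that $\pi_j^R$ has an open gap whose row block contains $J$ and whose column block carries the letter $\xi$. If $G_j=1$, then $\Delta_j=1$. Hence $g=\sum_{j\in\Near}p_jG_j$ satisfies $g\le p(\Delta=1)$. Each open gap contributes $w^2/(Rq)\ge\eta^2/R$ to $\bar\PE[G_j]$, so
\begin{equation}
\label{eq:first}
\bar\PE[g]\ge\frac{c_1}{\sqrt q}\,p(\Near)\,.
\end{equation}

Let $j,j'\in\Near$ with $|j-j'|\ge\ell$. By Step~1, $\pi_j^R$ and $\pi_{j'}^R$ lie in disjoint intervals of at most $\ell$ columns. List in increasing order the blocks which are row blocks of an open gap in both alignments. The corresponding column blocks $\beta_s$ and $\beta'_s$ form two increasing sequences. By (d),
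\[
\bar\PE[G_jG_{j'}]=\frac w{Rq}\sum_s\bigl|Y[\beta_s]\cap Y[\beta'_s]\bigr|\le\frac{2A_1}q\,.
\]
For the remaining pairs we use $G_jG_{j'}\le1$ and $p_{j'}\le\rme^{-\Phi}$. This gives
\begin{equation}
\label{eq:second}
\bar\PE[g^2]\le\frac{2A_1}q+2\ell\,\rme^{-\Phi}\,.
\end{equation}

Let $s_1=1.15\log\log n$, so that $\ell\rme^{-s_1}\to0$. Apply Lemma~\ref{lem:lecam}, the inequality $\min(z,\log2)\ge z-z^2$, and \eqref{eq:loss}--\eqref{eq:second}. On $\Good\cap\{\Phi\ge s_1\}$ we obtain
\[
\bar\PE\Bigl[\log\frac{Z'}Z\Bigr]\ge\frac1{\sqrt q}\Bigl(\frac{c_1\rme^\lambda}4-\frac{50\lambda}\eps-\frac{A_1\rme^{2\lambda}}{8\sqrt q}\Bigr)-o(1)\,,
\]
where the term $o(1)$ is deterministic. Since $\rme^\lambda=q^{1/100}$, the bracket is at least $2$ when $q$ is large. For large $n$, therefore,
\begin{equation}
\label{eq:drift}
\bar\PE\bigl[\log(Z'/Z)\bigr]\ge q^{-1/2}\qquad\text{on }\Good\cap\{\Phi\ge s_1\}\,.
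\end{equation}

\medskip
\emph{Step 3: symmetry.} Let $s_2=1.2\log\log n$. Let $\chi$ be the continuous function equal to $0$ below $s_1$, to $1$ above $s_2$, and linear in between. We always have $|\log(Z'/Z)|\le\lambda$ and $|\Phi'-\Phi|\le2\lambda$. Given $(Y,I,J)$, the pair $(X,X')$ is exchangeable. Hence
\[
\PE\Bigl[\chi(\Phi)\log\frac{Z'}Z\Bigr]=\frac12\,\PE\Bigl[\{\chi(\Phi)-\chi(\Phi')\}\log\frac{Z'}Z\Bigr]\le\frac{\lambda^2}{s_2-s_1}\to0\,.
\]
By \eqref{eq:drift}, the left side is at least $q^{-1/2}\,\PP[\Good\cap\{\Phi\ge s_2\}]-\lambda\PP[\Good^c]$. It follows that $\PP[\Phi\ge s_2]\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:content}}
\label{sec:proof:content}
In this proof we display the dependence on the second word. For $0\le j\le n-\ell$, let $Y^{(j)}$ be $Y$ with the segment $Y(j,j+\ell]$ erased. It is a uniform word of length $n-\ell$, and $(X,I,Y^{(j)})$ is independent of the erased segment.

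Send a position $k$ of $Y^{(j)}$ to the position $k$ of $Y$ if $k\le j$, and to $k+\ell$ otherwise. This map is injective and does not decrease $F+B$. Therefore $Z(Y)\ge Z(Y^{(j)})$. Moreover $F(j)+B(j+\ell)$, computed for $Y$, equals $F(j)+B(j)$ computed for $Y^{(j)}$. So, if $\Phi\le s$ and $D(j,j+\ell)\le d$,
\[
p_j(Y^{(j)})\ge\frac{\rme^{\lambda\{F(j)+B(j+\ell)\}}}{Z(Y)}=\rme^{-\Phi-\lambda D(j,j+\ell)}\ge\rme^{-s-\lambda d}\,.
\]
Let $\tilde Y$ be a uniform word of length $n-\ell$, independent of $(X,I)$. The probability in the statement is at most
\[
\rme^{s+\lambda d}\sum_{j=0}^{n-\ell}\PE\bigl[\mathbf 1_{\{Y(j,j+\ell]\in\mathcal Y\}}\,p_j(Y^{(j)})\bigr]=\rme^{s+\lambda d}\,|\mathcal Y|\,q^{-\ell}\ \PE\Bigl[\sum_{j=0}^{n-\ell}p_j(\tilde Y)\Bigr]\,,
\]
and the last sum equals one.

\section{Proofs of Section~\ref{sec:fluct}}
\label{sec:proofs:fluct}

\subsection{Proof of Lemma~\ref{lem:plant}}
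\label{sec:proof:plant}
For a word $x$ of length $N+k$, let $S(x)$ be the number of $i\in\{0,\dots,N\}$ with $x(i,i+k]=0^k$. Then $\PP[X^{0^k}=x]=S(x)q^{-N}/(N+1)$. Thus $f=S/\PE S$, where $\PE S=(N+1)q^{-k}$ is the mean under the uniform law.

Under that law, occurrences at $i$ and $i'$ are independent if $|i-i'|\ge k$. Otherwise they both happen with probability $q^{-k-|i-i'|}$. Hence $\Var S\le\{1+2/(q-1)\}\PE S\le3\PE S$, and
\[
\|\sqrt f-1\|_2^2\le\|f-1\|_2^2\le3/\PE S\,.
\]
The other inequality follows from the Cauchy--Schwarz inequality, because $\|\sqrt f+1\|_2\le2$.

\subsection{Proof of Proposition~\ref{prop:run}}
\label{sec:proof:run}
Suppose that $L(X^{0^t},Y)>L(X^{0^{t-1}},Y)$. An optimal alignment of $X^{0^t}$ must then match all $t$ inserted zeros, since erasing an unmatched one would give an alignment of $X^{0^{t-1}}$ of the same size. Let $(j,j']$ be the range of columns spanned by these $t$ matches. Then $F(j)+t+B(j')\ge L(X^{0^t},Y)\ge L(X,Y)$. So $Y(j,j']$ contains at least $t$ zeros, and $D(j,j')\le t$.

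Set $\ell=t\ceil{q^{0.52}}$ and $s=1.2\log\log n$. By Theorem~\ref{thm:loc}, we may work on the event $\{\Phi\le s\}$. As $q$ is large,
\[
\eps\ell/\sqrt q\ge\eps q^{0.02}\,t\ge2t\log q\ge t\,.
\]

\begin{enumerate}[label=(\alph*),wide=0pt,labelindent=\parindent]
\item Suppose that $j'-j\ge\ell$. Then $D(j,j+\ell)\le t\le\eps\ell/\sqrt q$. By Proposition~\ref{prop:holes}(i), the probability that this occurs with $Y(j,j+\ell]\notin\Poor_\ell$ tends to zero. By Proposition~\ref{prop:content}, the probability that it occurs with $Y(j,j+\ell]\in\Poor_\ell$ is at most
\[
2\exp(s+\lambda t-\eps\ell/\sqrt q)\le2\rme^sq^{-t}\,.
\]
\item Suppose that $j'-j=k<\ell$. The proportion of words of length $k$ with at least $t$ zeros is at most $\binom\ell tq^{-t}\le(2\rme q^{-0.48})^t$. Apply Proposition~\ref{prop:content} and sum over $k$. As $q$ is large, this case has probability at most
\[
\ell\,\rme^s\bigl(2\rme q^{-0.47}\bigr)^t\le\ell\,\rme^sq^{-0.45t}\,.
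\]
\end{enumerate}
We have $\rme^s=(\log n)^{1.2}$, $q^{-0.45t}\le(\log n)^{-1.26}$ and $\ell=O(\log\log n)$. Both bounds therefore tend to zero.

\subsection{Proof of Proposition~\ref{prop:fresh}}
\label{sec:proof:fresh}
Let $R=\max(N,n)$. By Lemma~\ref{lem:basic}(ii), with high probability $L(X,Y)\ge R/(20\sqrt q)\ge\eps R/(2\sqrt q)$. By Lemma~\ref{lem:gaps}(i), the optimal alignment then has, with high probability, at least $\eps R/(8\sqrt q)$ open gaps.

If $I$ lies in the row block of one of these gaps and its column block carries $\xi$, then the inserted letter yields one more match. Given $(X,Y)$, this has probability at least
\[
\frac{\eps R}{8\sqrt q}\cdot\frac{w^2}{(N+1)q}\ge\frac{c_1}{2\sqrt q}\,.
\]
The score cannot increase by more than one.

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof:main}
Let $\rho=\ceil{2M\sqrt n(\log n)^{-3/2}}+3$. For an integer $a$, define
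\[
\psi(z)=\min\{1,(z-a)_+/\rho\}\,,\qquad Q=\PE[\psi(L_{n,n})]-\PE[\psi(L_{n-1,n})]\,.
\]
We estimate $Q$ in two ways. All the terms $o(1)$ below are uniform in $a$.

First apply \Hone\ with $N=n-1$. The word $X^\xi$ is uniform of length $n$, and $L(X^\xi,Y)-L(X,Y)\in\{0,1\}$. For an integer $z$, the increment $\psi(z+1)-\psi(z)$ equals $1/\rho$ if $a\le z<a+\rho$, and vanishes otherwise. Proposition~\ref{prop:fresh} gives
\begin{equation}
\label{eq:lower}
\rho\,Q\ge\frac{c_1}{2\sqrt q}\Bigl\{\PP[a\le L_{n-1,n}<a+\rho]-o(1)\Bigr\}\,.
\end{equation}

Next apply \Hone\ with $N=n-t$, where $t$ is as in Proposition~\ref{prop:run}. The words $X^{0^t}$ and $X^{0^{t-1}}$ have lengths $n$ and $n-1$, and their scores against $Y$ differ by $0$ or $1$. Since $0\le\psi\le1$, Lemma~\ref{lem:plant} with $k=t$ and $k=t-1$ gives
\begin{equation}
\label{eq:upper}
\rho\,Q\le\PP\bigl[L(X^{0^t},Y)>L(X^{0^{t-1}},Y)\bigr]+2\rho\Bigl(\frac{3q^t}{n-t+1}\Bigr)^{1/2}\,.
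\end{equation}
The first term tends to zero by Proposition~\ref{prop:run}. The second is $O((\log n)^{-0.1})$, because $q^t\le q(\log n)^{2.8}$. Comparing \eqref{eq:lower} and \eqref{eq:upper},
\[
\sup_a\PP[a\le L_{n-1,n}<a+\rho]\to0\,.
\]
Erasing one letter couples $L_n$ and $L_{n-1,n}$ so that their difference is $0$ or $1$. By the choice of $\rho$, the first assertion of the theorem follows.

Taking $x=\PE L_n$ and $M=2$ shows that $\Var L_n\ge n/(\log n)^3$ for large $n$. The upper bound $\Var L_n\le n$ is that of \cite{Ste86}. Finally, McDiarmid's inequality gives $\PP[|L_n-\PE L_n|\ge z]\le2\exp(-z^2/n)$. Combined with the first assertion, this proves that $\log|L_n-\PE L_n|/\log n\to1/2$ in probability.

\end{document}
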